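\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ELS}{\mathrm{ELS}}
\newcommand{\OLS}{\mathrm{OLS}}
\newcommand{\OBC}{\mathrm{OBC}}

\begin{document}

\title[The online basis conjecture holds asymptotically]
{The online version of Rota's basis conjecture holds asymptotically
over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

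\begin{abstract}
Bases of an $n$-dimensional vector space arrive one at a time, and each
must at once be written as the next row of an array whose $n$ columns
are to stay linearly independent. We show that
$n-O(\sqrt n\log^{3/2}n)$ rows can always be placed, for every $n$ and
over every field, with no hypothesis on Latin squares. In a fixed
positive characteristic, about $n/2$ rows were known to be possible. If
the bases are known in advance, then our bound holds in every matroid.
Consequently, any $n$ bases of a rank-$n$ matroid are covered by
$n+O(\sqrt n\log^{3/2}n)$ transversal bases.
\end{abstract}

\maketitle

\section{Background}

Throughout, $K$ is a field, $[n]:=\{1,\ldots,n\}$, and $\log$ is the
natural logarithm. Our starting point is a conjecture recorded in
\cite{HR}.

\begin{conj}[Rota's basis conjecture]
If every row of an $n\times n$-array of vectors is a basis of $K^n$,
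then the entries can be permuted inside the rows so that every column
becomes a basis too.
\end{conj}

The conjecture is open, as is its extension to matroids, but several
approximate forms are known for all matroids. Geelen and Webb \cite{GW}
arranged about $\sqrt{2n}$ rows so that the columns are independent.
Pokrovskiy \cite{Pok} found $n-o(n)$ disjoint independent partial
transversals of size $n-o(n)$. Call a basis {\em transversal} if it has
one entry from each row. Aharoni and Berger \cite{AB} covered the array
by $2n$ transversal bases. Montgomery and Sauermann \cite{MS} lowered
this number to $n+o(n)$, and also found $n-o(n)$ disjoint transversal
bases. See \cite{AMPSZ} for related algorithmic work.

Bollen and Draisma \cite{BD} asked whether the permutations can be
chosen {\em online}: each row has to be arranged, irrevocably, before
the next one is shown. They write $\OBC_n(K)$ for the assertion that
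this is possible, and relate it to the numbers $\ELS(n)$ and $\OLS(n)$
of even and odd Latin squares of order $n$.

\begin{thm}[Bollen and Draisma] \label{thm:BD}
If $\ELS(n)-\OLS(n)$ is non-zero in $K$, then $\OBC_n(K)$ is true. On
the other hand, $\OBC_n(\CC)$ is false for all odd $n\geq3$.
\end{thm}

In characteristic zero and for even $n$, the hypothesis is the
Alon--Tarsi conjecture \cite{AT}. This is open in general, and known
when $n-1$ or $n+1$ is an odd prime \cite{Dri,Gly}. In characteristic
$p$ the hypothesis fails for all $n\geq p$, because $n!$ divides
$\ELS(n)-\OLS(n)$.

The strongest later results that we know of are due to Ercan
\cite{Erc}, who uses signed counts of $1$-factorisations of regular
bipartite graphs. In characteristic zero he arranges $n-1$ rows online
whenever $\ELS(n-1)\neq\OLS(n-1)$. Still in characteristic zero, but for
every $n$, he arranges the square online so that all columns have rank
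$n-O(n^{0.52})$ \cite[Corollary 10]{Erc}, and he proves a covering
result with the same error \cite[Theorem B]{Erc}. The exponent comes
from bounds on gaps between primes. In characteristic $p$, however,
these signed counts all vanish once the degree of the graph reaches
$2p-1$; see \cite[Theorem C]{Erc}, where this is credited to Juenemann.

For fixed $p$ and large $n$, the best bound appears to be the one for
algorithms that see only the matroid of the vectors disclosed so far.
Such an algorithm can place $\lceil n/2\rceil$ rows, and by an argument
of Pebody from the Polymath~12 project it cannot be sure of more than
$\lfloor n/2\rfloor+1$; see \cite{Poly} and \cite[Theorem D]{Erc}.

\section{Rectangular arrays, main results}

Let $\kappa(n,K)$ be the largest $k$ for which some online algorithm
arranges any $k$ bases of $V=K^n$ as the rows of a $k\times n$-array
with linearly independent columns. Each basis may depend on the earlier
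decisions of the algorithm. Thus $\OBC_n(K)$ says that $\kappa(n,K)=n$.

What should such an algorithm aim for? Suppose that $k$ rows have been
placed and that the columns span $V_1,\ldots,V_n$. A subspace $W$ that
lies in too many of the $V_j$ is fatal, since the next row may contain a
basis of $W$. The room that a set $J\subseteq[n]$ of columns has left
for $W$ is measured by
\begin{equation} \label{eq:e}
e(J,W):=\sum_{j\in J}\dim\bigl((W+V_j)/V_j\bigr).
\end{equation}
If all rows are the standard basis, arranged as a random Latin
rectangle, and $W$ is a coordinate subspace, then the expected value of
$e(J,W)$ is $(n-k)|J|\dim W/n$. We will show that, whatever the rows
are, an algorithm can keep $e(J,W)$ from dropping much below this value,
for all $J$ and all $W$ simultaneously. This leads to our main result.

\begin{thm} \label{thm:Main}
There is an absolute constant $C$ such that for every $n\geq2$ and every
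field $K$ we have
\[ \kappa(n,K)\geq n-C\sqrt n\,\log^{3/2}n. \]
\end{thm}

So, at the price of $n^{1/2+o(1)}$ rows, the positive half of
Theorem~\ref{thm:BD} needs no assumption on Latin squares, on the parity
of $n$, or on the characteristic. In a fixed positive characteristic the
theorem raises the known proportion of rows from $1/2$ to $1-o(1)$. In
characteristic zero it lowers the exponent of the error that is known
for all $n$ from about $0.52$ to $1/2+o(1)$, although the algebraic
results remain sharper for those $n$ that are close to a prime. We do
not prove $\OBC_n(K)$ itself in any new case.

By Pebody's bound, an algorithm as in Theorem~\ref{thm:Main} has to use
more than the matroid of the rows that it has seen. But the linear
structure can be traded for knowledge of the remaining rows.

\begin{thm} \label{thm:Matroid}
There is an absolute constant $C$ such that, in any matroid of rank
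$n\geq2$, any $k\leq n-C\sqrt n\log^{3/2}n$ bases can be arranged as the
rows of a $k\times n$-array with independent columns.
\end{thm}

Together, the two theorems give the covering theorem of \cite{MS} a
square-root error term, and make it online for vector spaces.

\begin{cor} \label{cor:Cover}
The $n^2$ entries of any $n$ bases of a rank-$n$ matroid can be
partitioned into $n+O(\sqrt n\log^{3/2}n)$ independent sets, each with
at most one entry from every basis. Hence they are covered by that many
transversal bases. For bases of $K^n$ the partition can be found online.
\end{cor}

\begin{proof}
Choose $N=n+O(\sqrt n\log^{3/2}n)$ with $N-C\sqrt N\log^{3/2}N\geq n$.
Add $N-n$ coloops to the matroid, or $N-n$ new standard basis vectors to
$K^n$, and append them to every row. Apply Theorem~\ref{thm:Matroid} or
Theorem~\ref{thm:Main} in rank $N$, and delete the new entries. Each
column that remains extends to a transversal basis by augmenting it from
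the rows that it misses.
\end{proof}

Section~\ref{sec:Row} shows that, when the columns have enough room, an
arrangement of one row that no small change improves is nearly as good
as an average choice. Section~\ref{sec:Vector} combines this with a
potential function to prove Theorem~\ref{thm:Main}, and
Section~\ref{sec:Matroid} adapts the argument to matroids. In
Section~\ref{sec:Open} we discuss what is left open.

\section{Arranging one row} \label{sec:Row}

Both theorems are vacuous for bounded $n$ once $C$ is large, so from now
on $n$ exceeds a suitable absolute constant. For $S\subseteq[n]$ write
$\|S\|:=\min(|S|,n-|S|)$, and set
\[ L:=\lceil 33000\log^2n\rceil. \]
We have made no attempt to optimise constants.

Let $M_1,\ldots,M_n$ be matroids on $[n]$, with rank functions
$\rk_1,\ldots,\rk_n$. Later, $M_j$ will describe the new row modulo the
$j$-th column. A permutation $\pi\in S_n$ is {\em admissible} if, for
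each $j$, the element $\pi(j)$ is not a loop of $M_j$. For a function
$c:[n]\times[n]\to\RR$, the {\em cost} of $\pi$ is
$c(\pi):=\sum_jc(j,\pi(j))$.

\begin{prop} \label{prop:Row}
Let $\theta>0$ and $0<\sigma\leq1/144$. Suppose that every $M_j$ has
rank at least $\theta$, and that
\begin{equation} \label{eq:Room}
\sum_{j\in J}\rk_j(S)\geq
\theta\left(\frac{|J||S|}{n}-\sigma\bigl(\|J\|+\|S\|\bigr)\right)
\quad\text{for all }J,S\subseteq[n].
\end{equation}
Then admissible permutations exist. Moreover, let $c\geq0$, and let
$C_j$ be the maximum of $\sum_{a\in I}c(j,a)$ over the independent sets
$I$ of $M_j$. If $\pi$ is admissible, and no admissible permutation that
differs from $\pi$ in at most $L$ places has smaller cost, then
\begin{equation} \label{eq:Cost}
c(\pi)\leq\frac{1+5\sigma}{\theta}\sum_{j=1}^nC_j.
\end{equation}
\end{prop}

We use two classical facts; see \cite[Chapters 17 and 40]{Sch}. The
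first is Egerv\'ary's duality theorem: for any $c$ there are real
numbers $\alpha_j,\beta_a$ and a permutation $\tau$ such that
$c(j,a)\geq\alpha_j+\beta_a$ for all $j,a$, with equality when
$a=\tau(j)$. The second is the formula
\[ C_j=\int_0^\infty\rk_j\bigl(\{a\mid c(j,a)>t\}\bigr)\,dt, \]
which expresses that the greedy algorithm finds an independent set of
maximal weight.

\begin{proof}[Proof of Proposition~\ref{prop:Row}]
It is enough to prove \eqref{eq:Cost} for every $\pi\in S_n$ whose cost
cannot be lowered by {\em any} change in at most $L$ places. Indeed,
give $(j,a)$ cost $1$ if $a$ is a loop of $M_j$ and cost $0$ otherwise.
Then all $C_j$ vanish, so a cheapest permutation has cost $0$ and is
admissible. And for $c$ and $\pi$ as in the proposition, we can raise
the cost of all loops above $c(\pi)$ without affecting $c(\pi)$ or the
$C_j$. So let $\pi$ be locally optimal among all permutations. After
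relabelling the common ground set of the $M_j$, we may assume that $\pi$
is the identity.

\medskip
{\em Step 1: truncated ranks.}
Put $r:=\theta/(1+5\sigma)$ and
\[ g_j(S):=\min\bigl(1,\rk_j(S)/r\bigr),\qquad
g_J(S):=\sum_{j\in J}g_j(S). \]
Each $g_j$ is increasing, with $g_j(\emptyset)=0$ and $g_j([n])=1$. We
claim that
\begin{align}
g_J(S)&\geq |J||S|/n-2\sigma\bigl(\|J\|+\|S\|\bigr), \label{eq:G1}\\
g_{[n]}(S)&\geq |S|+\sigma\|S\|. \label{eq:G2}
\end{align}
Let $I:=\{j\in J\mid\rk_j(S)<r\}$, and write $i:=|I|$, $u:=|J|-i$,
$x:=|S|/n$ and $Q:=u(1-x)+ix$. Applying \eqref{eq:Room} to $I$ gives
\begin{align*}
g_J(S)&\geq u+(1+5\sigma)ix-2\sigma\bigl(\|I\|+\|S\|\bigr)\\
&\geq|J|x+5\sigma Q-2\sigma\bigl(\|I\|+\|S\|\bigr).
\end{align*}
Now $\|I\|\leq\|J\|+\min(u,i)\leq\|J\|+Q$ and $Q\geq|J|\,\|S\|/n$. Hence
\[ g_J(S)\geq|J|x+3\sigma|J|\,\|S\|/n-2\sigma\bigl(\|J\|+\|S\|\bigr), \]
which implies both \eqref{eq:G1} and \eqref{eq:G2}.

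\medskip
{\em Step 2: reduced costs.}
Take $\alpha,\beta,\tau$ from Egerv\'ary's theorem. Moving a constant
from $\alpha$ to $\beta$, we may assume that $\beta\geq0$. The {\em
reduced cost} $\tilde c(j,a):=c(j,a)-\alpha_j-\beta_a$ is non-negative
and vanishes for $a=\tau(j)$. For $y\in\RR_{\geq0}^n$ consider the
Lov\'asz extension
\[ \hat g_j(y):=\int_0^\infty g_j\bigl(\{a\mid y_a>t\}\bigr)\,dt. \]
It is increasing in $y$. Since $g_j([n])=1$, adding a constant to all
entries of $y$ adds that constant to $\hat g_j(y)$, as long as the
entries stay non-negative. Define
\[ \Gamma:=\sum_j\hat g_j\bigl(\tilde c(j,\cdot)+\beta\bigr)
-\sum_a\beta_a. \]
Then
\[ \sum_j\alpha_j+\sum_a\beta_a+\Gamma
=\sum_j\hat g_j\bigl(c(j,\cdot)\bigr)\leq\frac1r\sum_jC_j, \]
so \eqref{eq:Cost} will follow once we show that
$\tilde c(\pi)\leq\Gamma$.

For $y\in\RR^n$ put
\[ \osc(y):=\min_{\mu\in\RR}\sum_a|y_a-\mu|
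=\int_\RR\bigl\|\{a\mid y_a>t\}\bigr\|\,dt. \]
The two expressions agree because the minimum is attained at a median of
$y$, and the first shows that $\osc$ is a seminorm. Writing
$A_t:=\{a\mid\beta_a>t\}$, we obtain from $\tilde c\geq0$ and
\eqref{eq:G2} that
\begin{equation} \label{eq:Osc}
\Gamma\geq\int_\RR\bigl(g_{[n]}(A_t)-|A_t|\bigr)\,dt
\geq\sigma\osc(\beta).
\end{equation}
Here the integrand vanishes for $t<0$. In particular, $\Gamma\geq0$.

\medskip
{\em Step 3: cheap pairs.}
Let $J,S\subseteq[n]$ be non-empty, and put $b:=\min(|J|,|S|)$. We claim
that
\begin{equation} \label{eq:Cheap}
|J|+|S|+b\geq n\quad\Longrightarrow\quad
m:=\min_{j\in J,\,a\in S}\tilde c(j,a)\leq444\,\Gamma/b.
\end{equation}
Under this hypothesis the larger of $J,S$ has at least $\max(b,n-2b)\geq
n/3$ elements. Hence $\|J\|,\|S\|\leq2b$ and $|J||S|/n\geq b/3$. Let
$\beta':=\beta+m1_S$ and $A'_t:=\{a\mid\beta'_a>t\}\supseteq A_t$. Since
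$\tilde c(j,\cdot)+\beta\geq\beta'$ for $j\in J$, we have
\[ \Gamma\geq\int_\RR\varphi(t)\,dt,\quad\text{where }
\varphi(t):=g_J(A'_t)+g_{[n]\setminus J}(A_t)-|A_t|. \]
By \eqref{eq:G2} the function $\varphi$ is non-negative, and by
\eqref{eq:G1} it satisfies
\[ \varphi(t)\geq\frac{|J|}{n}\,|A'_t\setminus A_t|
-2\sigma\bigl(2\|J\|+\|A_t\|+\|A'_t\|\bigr). \]
Let $\mu$ be a median of $\beta$ and $\ell:=2\osc(\beta)/b$, and
integrate the last inequality over $[\mu-\ell,\mu+\ell+m]$ only. At most
$b/2\leq|S|/2$ elements $a$ have $|\beta_a-\mu|>\ell$, and every other
element of $S$ contributes $m$ to the integral of $|A'_t\setminus A_t|$.
Furthermore, $\osc(\beta')\leq\osc(\beta)+m\|S\|$. Therefore
\begin{align*}
\Gamma&\geq\frac{mb}{6}
-2\sigma\bigl(4b(2\ell+m)+2\osc(\beta)+2bm\bigr)\\
&=\Bigl(\frac16-12\sigma\Bigr)mb-36\sigma\osc(\beta)
\geq\frac{mb}{12}-36\,\Gamma,
\end{align*}
where the last step uses \eqref{eq:Osc}. This proves \eqref{eq:Cheap}.

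\medskip
{\em Step 4: short cheap walks.}
Regard $(j,a)$ as an arc from $j$ to $a$. For an integer $1\leq b\leq
n/4$, let $H_b$ be the directed graph on $[n]$ formed by the arcs of
reduced cost at most $444\,\Gamma/b$.

In $H_b$, every set $B$ with $b\leq|B|\leq n/2$ has at least
$\frac32|B|$ out-neighbours. Otherwise the set $S$ of vertices that
receive no arc from $B$ has $|S|>n-\frac32|B|\geq n/4\geq b$. Both
$2|B|+|S|$ and $|B|+2|S|$ then exceed $n$, so \eqref{eq:Cheap} yields an
arc of $H_b$ from $B$ to $S$, a contradiction. The same argument applies
to in-neighbours.

Say that $B$ {\em spreads in $t$ steps} if more than $n/2$ vertices can
be reached from $B$ along at most $t$ arcs of $H_b$. By the above, every
set of at least $b$ vertices spreads in $\lceil\log_{3/2}n\rceil$ steps.
If a set that spreads in $t$ steps is cut into two nearly equal parts,
then one part reaches more than $n/4$ vertices in $t$ steps, and hence
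spreads in $t+2$ steps. By repeated halving, every set of $b$ vertices
contains a single vertex that spreads in
\[ \rho:=\lceil\log_{3/2}n\rceil+2\lceil\log_2n\rceil\leq6\log n \]
steps. Call a vertex {\em $b$-good} if it spreads in $\rho$ steps both
in $H_b$ and in the reverse of $H_b$. We have shown that at most
$2(b-1)$ vertices are not $b$-good.

Let $b(j)\geq1$ be the largest integer $b\leq n/4$ for which $j$ is
$b$-good, and let $b_1\leq\cdots\leq b_n$ be these numbers in increasing
order. If $b_i+1\leq n/4$, then at least $i$ vertices are not
$(b_i+1)$-good, so $i\leq2b_i$. If not, then $b_i>n/4-1\geq n/5$. In
both cases $b_i\geq i/5$. With $p(j):=444\,\Gamma/b(j)$ we thus have
\begin{equation} \label{eq:Tolls}
\sum_jp(j)\leq444\,\Gamma\cdot5(1+\log n)\leq2664\,\Gamma\log n.
\end{equation}
Any two sets of more than $n/2$ vertices meet. So for all $j,j'$ there
is a walk from $j$ to $j'$ with at most $\rho$ arcs of $H_{b(j)}$
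followed by at most $\rho$ arcs of $H_{b(j')}$. Its reduced cost is at
most $\rho\,(p(j)+p(j'))$.

\medskip
{\em Step 5: local optimality.}
A directed cycle with at most $L$ arcs defines a permutation that
differs from the identity $\pi$ in at most $L$ places. Hence its reduced
cost is at least the sum of $\tilde c(j,j)$ over the tails $j$ of its
arcs. The same holds for a closed walk with at most $L$ arcs, with tails
counted with multiplicity, because such a walk decomposes into cycles.

Let $q:=\lceil32000\log^2n\rceil$, so that $q+2\rho\leq L$. From a
vertex $j$, walk through $\tau(j),\tau^2(j),\ldots,\tau^q(j)$ at reduced
cost zero, and return to $j$ as in Step~4. This gives
\[ \sum_{i=0}^{q-1}\tilde c\bigl(\tau^i(j),\tau^i(j)\bigr)
\leq\rho\,\bigl(p(j)+p(\tau^q(j))\bigr). \]
Summing over $j$ and using \eqref{eq:Tolls}, we find
\[ q\,\tilde c(\pi)\leq2\rho\sum_jp(j)\leq31968\,\Gamma\log^2n
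\leq q\,\Gamma. \]
So $\tilde c(\pi)\leq\Gamma$, as required in Step~2.
\end{proof}

\section{Vector spaces} \label{sec:Vector}

We now turn to Theorem~\ref{thm:Main}. One would like to control the
numbers \eqref{eq:e} by a sum of exponentials, one for each pair
$(J,W)$, as in the method of conditional expectations. But there are far
too many subspaces, even over the field with two elements. We therefore
sum over $J$ only and maximise over $W$, and we smooth the maximum by
adding a random multiple of $\dim W$.

The ingredients have precedents. As the multiple varies, the maximisers
run through a Harder--Narasimhan filtration. Its matroid counterpart,
the principal partition, underlies the online algorithms of
\cite{HJPSZ}, and nested dense sets with nearby thresholds guide the
exchanges in \cite{MS}. Smoothing by a Laplace variable is familiar from
online learning \cite{KV}.

For a subspace $W\subseteq V=K^n$ write $\|W\|:=\min(\dim W,\codim W)$.
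Let $\cF$ be the space of those real functions of pairs $(J,W)$, with
$J\subseteq[n]$ and $W$ a subspace, that take only finitely many values.
A {\em test} is a pair $\omega=(J,\iota)$, where $J\subseteq[n]$ and
$\iota$ is one of the two functions $\dim$ and $\codim$. Let $\nu$ be
the probability measure on $\RR$ with density $\frac12\exp(-|x|)$. For
$\Delta\in\cF$ and $s>0$ put $T:=s/\log n$ and
\begin{align*}
G_{\omega,x}(W)&:=\Delta(J,W)-s\bigl(\|J\|+\iota(W)+2\bigr)+Tx\dim W,\\
F_\omega&:=\int_\RR\max_WG_{\omega,x}(W)\,d\nu(x),\\
N_s(\Delta)&:=T\log\sum_\omega\exp(F_\omega/T).
\end{align*}
The number $N_s(\Delta)$ is our potential. As a function of $x$, the
maximum above is a maximum of finitely many affine functions. So we can
choose maximisers $W_{\omega,x}$ that are piecewise constant in $x$,
with finitely many pieces. Draw a test $\omega=(J,\iota)$ with
probability proportional to $\exp(F_\omega/T)$, and independently draw
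$x$ from $\nu$. We call $(J,W_{\omega,x})$ the {\em random pair} of
$(s,\Delta)$, and write $\EE f$ for the expected value of $f\in\cF$ at
this pair.

\begin{lm} \label{lm:Potential}
The potential has the following properties.
\begin{enumerate}
\item $N_s(\Delta)\geq\Delta(J,W)-s(\|J\|+\|W\|+2)$ for all $J$ and $W$.
\item $N_s(0)\leq0$.
\item $N_{s'}(\lambda\Delta)\leq\lambda N_s(\Delta)$ whenever
$\lambda>0$ and $s'\geq\lambda s$.
\item $N_s(\Delta+f)\geq N_s(\Delta)+\EE f$ for all $f\in\cF$, where
$\EE$ refers to the random pair of $(s,\Delta)$.
\end{enumerate}
\end{lm}

\begin{proof}
For (1), take $\omega=(J,\iota)$ with $\iota(W)=\|W\|$, and use that
$N_s(\Delta)\geq F_\omega\geq\int G_{\omega,x}(W)\,d\nu(x)$ and that
$\nu$ has mean zero.

For (2), the maximum of $(Tx-s)\dim W$ is $nT\max(x-\log n,0)$, and this
has integral $T/2$. Since $Tx\dim W-s\codim W=Txn+(-Tx-s)\codim W$ and
$\nu$ is symmetric, we get the same value for $\iota=\codim$. So
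$F_\omega=T/2-s(\|J\|+2)$. Now
\begin{equation} \label{eq:Count}
\sum_{J\subseteq[n]}n^{-\|J\|}\leq2(1+1/n)^n\leq6,
\end{equation}
and hence $\sum_\omega\exp(F_\omega/T)\leq12\exp(1/2)\,n^{-2}\leq1$.

For (3), note that $G_{\omega,x}(W)$ is linear in $(s,\Delta)$. Hence
$F_\omega$ is positively homogeneous and subadditive in $(s,\Delta)$. So
is $N_s(\Delta)$, by H\"older's inequality in the form
\[ \sum_\omega\exp\frac{F_\omega+F'_\omega}{T+T'}\leq
\Bigl(\sum_\omega\exp\frac{F_\omega}{T}\Bigr)^{\frac{T}{T+T'}}
\Bigl(\sum_\omega\exp\frac{F'_\omega}{T'}\Bigr)^{\frac{T'}{T+T'}}. \]
For $s'=\lambda s$ we thus have equality in (3). For $s'>\lambda s$ we
have $N_{s'}(\lambda\Delta)\leq\lambda N_s(\Delta)+N_{s'-\lambda s}(0)$,
and (2) applies.

For (4), evaluating at the old maximisers shows that adding $f$ to
$\Delta$ changes $F_\omega$ by at least
$d_\omega:=\int f(J,W_{\omega,x})\,d\nu(x)$. So the potential changes by
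at least $T\log\EE\exp(d_\omega/T)$. By Jensen's inequality this is at
least $\EE d_\omega=\EE f$.
\end{proof}

The next lemma is an approximate converse to (4) for small changes. A
function $G$ on subspaces is {\em supermodular} if
$G(U+W)+G(U\cap W)\geq G(U)+G(W)$ for all $U,W$. Since $\dim$ is modular
and $(U\cap W)+V_j\subseteq(U+V_j)\cap(W+V_j)$, the function
$-e(J,\cdot)$ from \eqref{eq:e} is supermodular. Adding a constant or a
multiple of $\dim$ preserves this property.

\begin{lm} \label{lm:Local}
Let $\Delta\in\cF$ and $\Delta'=\Delta+h^+-h^-$ both be supermodular in
$W$ for every $J$, where $h^+,h^-\in\cF$ take values in $[0,L]$ and are
weakly increasing in $W$. Suppose that $y:=(L+1)/T\leq1/10$ and that
$N_s(\Delta')\geq N_s(\Delta)$. Then, for the random pair of
$(s,\Delta)$,
\[ \EE h^+\geq(1-6y)\,\EE h^-. \]
\end{lm}

\begin{proof}
We start with a standard observation; compare \cite{Top}. If $G$ is
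supermodular and $H-G$ is strictly increasing, then every maximiser $U$
of $G$ lies in every maximiser $W$ of $H$. Indeed, if $U\not\subseteq
W$, then
\[ H(U+W)-H(W)>G(U+W)-G(W)\geq G(U)-G(U\cap W)\geq0, \]
which is impossible.

Fix a test $\omega=(J,\iota)$, and mark the objects that belong to
$\Delta'$ with a prime. The differences $G'_{\omega,x}-G_{\omega,x-y}$
and $G_{\omega,x+y}-G'_{\omega,x}$ are $(L+1)\dim W\pm(h^+-h^-)(J,W)$,
and both are strictly increasing in $W$. Therefore
\[ W_{\omega,x-y}\subseteq W'_{\omega,x}\subseteq W_{\omega,x+y}, \]
and it follows that
\[ \max G'_{\omega,x}\leq\max G_{\omega,x}
+h^+(J,W_{\omega,x+y})-h^-(J,W_{\omega,x-y}). \]
A shift by $y$ changes the density of $\nu$ by a factor between
$\exp(-y)$ and $\exp(y)$. With
$a^\pm_\omega:=\int h^\pm(J,W_{\omega,x})\,d\nu(x)\in[0,L]$, integration
gives
\begin{equation} \label{eq:Shift}
\frac{F'_\omega-F_\omega}{T}\leq
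z_\omega:=\frac{\exp(y)\,a^+_\omega-\exp(-y)\,a^-_\omega}{T}.
\end{equation}
We have $|z_\omega|\leq\exp(y)L/T\leq2y<1$, so
\[ \exp(z_\omega)-1\leq z_\omega+2y|z_\omega|\leq
\frac{(1+2y)\exp(y)\,a^+_\omega-(1-2y)\exp(-y)\,a^-_\omega}{T}. \]
The assumption $N_s(\Delta')\geq N_s(\Delta)$ implies
$\EE\exp(z_\omega)\geq1$. Taking expectations, we find
\[ \EE h^+\geq\frac{1-2y}{1+2y}\exp(-2y)\,\EE h^-
\geq(1-2y)^3\,\EE h^-\geq(1-6y)\,\EE h^-. \qedhere \]
\end{proof}

A {\em position of height $k$} is a tuple $(V_1,\ldots,V_n)$ of
$k$-dimensional subspaces of $V$. Put
\[ \Lambda:=2\sqrt{(L+1)\log n}=O(\log^{3/2}n). \]
For a real number $0<\theta\leq n-k$, we call the position {\em
$\theta$-balanced} if
\[ N_{\Lambda\sqrt\theta}(\Delta)\leq0,\quad\text{where }
\Delta(J,W):=\frac{\theta\,|J|\dim W}{n}-e(J,W). \]

\begin{prop} \label{prop:Step}
Let $(V_j)_j$ be a $\theta$-balanced position of height $k$, with
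$\theta\geq(432\Lambda)^2$, and let $v_1,\ldots,v_n$ be any basis of
$V$. Then there is a $\pi\in S_n$ such that
$(V_j+\langle v_{\pi(j)}\rangle)_j$ is a $\theta'$-balanced position of
height $k+1$, where
\[ \theta':=\theta-1-21\Lambda/\sqrt\theta. \]
\end{prop}

\begin{proof}
Let $e$ and $\Delta$ belong to the given position, and set
\[ s:=\Lambda\sqrt\theta,\qquad s':=\Lambda\sqrt{\theta'},\qquad
\sigma:=\frac{3s}{\theta}\leq\frac1{144},\qquad
\delta:=\frac{1+7\sigma}{\theta}. \]
Then $\theta'=(1-\delta)\theta$ and $\theta/4\leq\theta'\leq n-k-1$.

Define matroids $M_j$ on $[n]$ by
$\rk_j(S):=\dim((W_S+V_j)/V_j)$, where $W_S$ is the $|S|$-dimensional
span of the $v_a$ with $a\in S$. They have rank $n-k\geq\theta$.
Condition \eqref{eq:Room} is then clear for $S=\emptyset$ and $S=[n]$.
For all other $S$ it follows from Lemma~\ref{lm:Potential}(1) applied to
$W_S$, because $\|S\|+2\leq3\|S\|$. So by Proposition~\ref{prop:Row}
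there are admissible permutations, that is, permutations $\pi$ with
$v_{\pi(j)}\notin V_j$ for all $j$.

For an admissible $\pi$, the new position has height $k+1$, and its
function \eqref{eq:e} is $e-h_\pi$, where
\[ h_\pi(J,W):=\bigl|\{j\in J\mid v_{\pi(j)}\in W+V_j\}\bigr|. \]
So we need an admissible $\pi$ with $N_{s'}(\Delta_\pi)\leq0$, where
\begin{equation} \label{eq:New}
\Delta_\pi:=\frac{\theta'|J|\dim W}{n}-(e-h_\pi)
=(1-\delta)\Delta+h_\pi-\delta e.
\end{equation}
Each $\Delta_\pi$ comes from a position, and is therefore supermodular
in $W$. Choose an admissible $\pi$ that minimises $N_{s'}(\Delta_\pi)$.
From now on, $(J,W)$ is the random pair of $(s',\Delta_\pi)$. Define
\[ c_0(j,a):=\PP\bigl(j\in J\text{ and }v_a\in W+V_j\bigr), \]
so that $c_0(\pi)=\EE h_\pi$.

Let $\pi'$ be admissible, and suppose that the set $Z$ of places where
it differs from $\pi$ has at most $L$ elements. Then
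$\Delta_{\pi'}=\Delta_\pi+h^+-h^-$, where
$h^+(J,W):=h_{\pi'}(J\cap Z,W)$ and $h^-(J,W):=h_\pi(J\cap Z,W)$.
Lemma~\ref{lm:Local} applies at $(s',\Delta_\pi)$, with
\[ y=\frac{(L+1)\log n}{s'}=\frac{\Lambda}{4\sqrt{\theta'}}
\leq\frac{\Lambda}{2\sqrt\theta}=\frac\sigma6, \]
and gives
\[ \sum_{j\in Z}c_0(j,\pi'(j))\geq
(1-\sigma)\sum_{j\in Z}c_0(j,\pi(j)). \]
Let $c$ be obtained from $c_0$ by multiplying the $n$ values
$c_0(j,\pi(j))$ by $1-\sigma$. The last inequality says that $\pi$ and
$c$ satisfy the optimality condition of Proposition~\ref{prop:Row}.

An independent set of $M_j$ contains at most $\dim((W+V_j)/V_j)$
elements $a$ with $v_a\in W+V_j$. Since $c\leq c_0$, this shows that
$\sum_jC_j\leq\EE e$. Hence \eqref{eq:Cost} yields
\[ \EE h_\pi=\frac{c(\pi)}{1-\sigma}
\leq\frac{1+5\sigma}{(1-\sigma)\theta}\,\EE e\leq\delta\,\EE e. \]
Now apply Lemma~\ref{lm:Potential}(4) at $(s',\Delta_\pi)$ to
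$f:=\delta e-h_\pi$, which has $\EE f\geq0$. By \eqref{eq:New}, and then
by Lemma~\ref{lm:Potential}(3) with
$s'=\sqrt{1-\delta}\,s\geq(1-\delta)s$, we obtain
\[ N_{s'}(\Delta_\pi)\leq N_{s'}\bigl((1-\delta)\Delta\bigr)
\leq(1-\delta)N_s(\Delta)\leq0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Put $\theta_0:=n$ and
$\theta_{i+1}:=\theta_i-1-21\Lambda/\sqrt{\theta_i}$, and let $k$ be the
first index with $\theta_k<(432\Lambda)^2$. For the position of height
$0$ and $\theta=n$ we have $\Delta=0$, so this position is
$\theta_0$-balanced by Lemma~\ref{lm:Potential}(2). The algorithm
arranges each arriving row as in Proposition~\ref{prop:Step}, which uses
no information about later rows. After $i\leq k$ rows the column spaces
form a $\theta_i$-balanced position of height $i$. In particular the
columns are independent, so $\kappa(n,K)\geq k$.

For $i<k$ we have $\theta_i\geq k-i$, and in particular $k\leq n$. Hence
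\[ n-\theta_k=k+21\Lambda\sum_{i<k}\theta_i^{-1/2}
\leq k+42\Lambda\sqrt n. \]
Thus $k\geq n-42\Lambda\sqrt n-(432\Lambda)^2
=n-O(\sqrt n\log^{3/2}n)$, with a constant that does not depend on $K$.
\end{proof}

\begin{re}
We make no claim of efficiency, but the rule is a finite procedure even
if $K$ is infinite. We may replace $K$ by its algebraic closure. The
potential of a position depends only on which of the finitely many
tuples $(\dim W,\dim(W+V_1),\ldots,\dim(W+V_n))$ occur. By quantifier
elimination, this is decided by testing finitely many polynomials in the
coordinates of the given vectors for vanishing.
\end{re}

\begin{re}
Theorem~\ref{thm:Main} also holds when each row consists of $n$
independent vectors in $K^d$, with $d\geq n$. Multiply all vectors by
one $n\times d$-matrix of indeterminates $t_{ab}$. Each row becomes a
basis of $K(t_{ab})^n$, because its determinant has a non-zero
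specialisation, and a column whose image is independent is itself
independent. The same reduction applies to the first half of
Theorem~\ref{thm:BD}, as asked at the end of \cite{BD}. Generic
quotients are also used in \cite{Erc2}.
\end{re}

\section{Matroids} \label{sec:Matroid}

When the rows are known beforehand, only their subsets need watching.
There are few enough of these that no smoothing is required.

\begin{proof}[Proof of Theorem~\ref{thm:Matroid}]
Let $B_1,\ldots,B_k$ be the bases, where $k\leq n$. After adding
parallel elements we may assume that they are disjoint. We make the
following substitutions in Section~\ref{sec:Vector}. A position of
height $i$ is an $n$-tuple $(V_j)_j$ of independent sets of size $i$.
The variable $W$ ranges over the sets that are contained in one of
$B_1,\ldots,B_k$. We read $\dim W$ as $|W|$, $\|W\|$ as
$\min(|W|,n-|W|)$, and $W+V_j$ as the closure of $W\cup V_j$, and we put
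\[ e(J,W):=\sum_{j\in J}\bigl(\rk(W\cup V_j)-|V_j|\bigr). \]
A test is now a pair $\omega=(J,W)$, with
\[ F_\omega:=\Delta(J,W)-s\bigl(\|J\|+\|W\|+2\bigr). \]
The potential $N_s(\Delta)$ is defined from the $F_\omega$ as before,
and the random pair is a test drawn with probability proportional to
$\exp(F_\omega/T)$.

Part (1) of Lemma~\ref{lm:Potential} is immediate. Part (2) holds
because, for $\Delta=0$, two applications of \eqref{eq:Count} give
$\sum_\omega\exp(F_\omega/T)\leq36k/n^2\leq1$. Parts (3) and (4) follow
from the inequalities of H\"older and Jensen as before, now with
$d_\omega=f(J,W)$.

Lemma~\ref{lm:Local} holds without any supermodularity assumption.
Indeed, that assumption served only to prove \eqref{eq:Shift}, and now
$F'_\omega-F_\omega=a^+_\omega-a^-_\omega$ with
$a^\pm_\omega:=h^\pm(J,W)$.

Finally, consider Proposition~\ref{prop:Step} for a basis
$\{v_1,\ldots,v_n\}$ that is one of $B_1,\ldots,B_k$. Put
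$W_S:=\{v_a\mid a\in S\}$ and $\rk_j(S):=\rk(W_S\cup V_j)-|V_j|$. Each
$W_S$ is one of our sets $W$, so \eqref{eq:Room} follows as before. The
rest of the proof uses two facts, both valid in any matroid. First,
adding to $V_j$ an element $v$ outside its closure lowers
$\rk(W\cup V_j)-|V_j|$ by one if $v$ lies in the closure of $W\cup V_j$,
and leaves it unchanged otherwise. Second, a set that is independent in
the contraction by $V_j$ has at most $\rk(W\cup V_j)-|V_j|$ elements in
that closure. So Proposition~\ref{prop:Step} holds for these bases, and
the count in the proof of Theorem~\ref{thm:Main} completes the argument.
\end{proof}

\section{Further remarks} \label{sec:Open}

Theorem~\ref{thm:Main} determines $\kappa(n,K)$ asymptotically, but we
have no reason to think that its error term is of the right order. By
Theorem~\ref{thm:BD} one row must sometimes be given up, and we know of
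no example where two must.

\begin{prb} \label{prb:Exact}
Is $\kappa(n,K)\geq n-1$ for every $n$ and every field $K$? Failing
that, is $n-\kappa(n,K)$ bounded by a power of $\log n$?
\end{prb}

We have not been able to decide either question, and we close with three
comments on what is missing.

First, the square root comes from a balance between two losses. With
tolerance $s$ in the potential, each row lowers $\theta$ by $1$, plus a
term of order $s/\theta$ from Proposition~\ref{prop:Row}, plus a term of
order $L\log n/s$ from Lemma~\ref{lm:Local}. The two extra terms cannot
both be smaller than $\theta^{-1/2}$. A smaller $L$ would improve the
logarithmic factor, but the exponent $1/2$ would remain.

Second, we say little about the last rows. If these are placed
arbitrarily, then every column of the square has rank
$n-O(\sqrt n\log^{3/2}n)$, yet none need be a basis. It would be
interesting to know whether, over every field, an online algorithm can
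make $n-o(n)$ columns into bases, as is possible offline by \cite{MS}.

Third, the proof of Theorem~\ref{thm:Matroid} needs the list of bases in
advance, but not their order. So it remains valid when an adversary
decides, after each row, which of the listed bases comes next. The
barrier at $n/2$ rows for general matroids is thus caused by not knowing
the future bases, and not by having to commit to each row in turn.

\begin{thebibliography}{99}

\bibitem{AB}
R.~Aharoni and E.~Berger, The intersection of a matroid and a simplicial
complex, {\em Trans. Amer. Math. Soc.} 358 (2006), 4895--4917.

\bibitem{AT}
N.~Alon and M.~Tarsi, Colorings and orientations of graphs,
{\em Combinatorica} 12 (1992), 125--134.

\bibitem{AMPSZ}
S.~Arndt, B.~Moseley, K.~Pruhs, C.~Swamy and M.~Zlatin, Approximation
algorithms for matroid-intersection coloring with applications to Rota's
basis conjecture, arXiv:2604.03735.

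\bibitem{BD}
G.~P.~Bollen and J.~Draisma, An online version of Rota's basis
conjecture, {\em J. Algebraic Combin.} 41 (2015), 1001--1012;
arXiv:1312.5953.

\bibitem{Poly}
T.~Y.~Chow, Rota's basis conjecture: Polymath 12, post 3, {\em The
polymath blog}, 5 May 2017.

\bibitem{Dri}
A.~A.~Drisko, On the number of even and odd Latin squares of order
$p+1$, {\em Adv. Math.} 128 (1997), 20--35.

\bibitem{Erc}
E.~Ercan, Rota's basis conjecture in dimension and characteristic $p$,
arXiv:2612.11136.

\bibitem{Erc2}
E.~Ercan, Linear saturation for Rota's basis conjecture in every rank,
and two copies in almost every even rank, arXiv:2612.11180.

\bibitem{GW}
J.~Geelen and K.~Webb, On Rota's basis conjecture, {\em SIAM J. Discrete
Math.} 21 (2007), 802--804.

\bibitem{Gly}
D.~G.~Glynn, The conjectures of Alon--Tarsi and Rota in dimension prime
minus one, {\em SIAM J. Discrete Math.} 24 (2010), 394--399.

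\bibitem{HJPSZ}
D.~Hathcock, B.~Jin, K.~Patton, S.~Sarkar and M.~Zlatin, The online
submodular assignment problem, arXiv:2401.06981.

\bibitem{HR}
R.~Huang and G.-C.~Rota, On the relations of various conjectures on
Latin squares and straightening coefficients, {\em Discrete Math.} 128
(1994), 225--236.

\bibitem{KV}
A.~Kalai and S.~Vempala, Efficient algorithms for online decision
problems, {\em J. Comput. System Sci.} 71 (2005), 291--307.

\bibitem{MS}
R.~Montgomery and L.~Sauermann, Asymptotically-tight packing and
covering with transversal bases in Rota's basis conjecture,
arXiv:2508.05601.

\bibitem{Pok}
A.~Pokrovskiy, Rota's basis conjecture holds asymptotically,
arXiv:2008.06045.

\bibitem{Sch}
A.~Schrijver, {\em Combinatorial Optimization: Polyhedra and
Efficiency}, Springer, Berlin, 2003.

\bibitem{Top}
D.~M.~Topkis, Minimizing a submodular function on a lattice,
{\em Oper. Res.} 26 (1978), 305--321.

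\end{thebibliography}

\end{document}
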